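\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\cH{\mathcal H}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cK{\mathcal K}
\def\cR{\mathcal R}
\def\cW{\mathcal W}
\def\m{\mathfrak m}
\def\re{\operatorname{Re}}

\begin{document}
\title[NLS on five-dimensional manifolds]{Weighted bilinear estimates and global regularity for the nonlinear Schr\"odinger equation on five-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed Riemannian manifold of dimension five, we show that the Schr\"odinger equation with a nonlinearity of degree at most $5/3$ has a unique global solution for each datum in $H^2$. This solution is smooth if the datum and the nonlinearity are. No assumption is made on the metric or on the size of the datum. The proof rests on an estimate of $\iint |a|^{2/3}|b|^2$ for two Schr\"odinger waves $a,b$ with different velocities.
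\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $5$. We consider the equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u=F(u),\qquad u(0)=u_0 .
\end{equation}
Here $F:\C\to\C$ is of class $C^1$ in the real sense, it is the gradient of a real radial function $W$ with $W(0)=0$, and
\begin{equation}\label{hyp}
|F'(z)-F'(z')|\le C\,(1+|z-z'|)^{2/3}.
\end{equation}
The main examples are $\pm|u|^{p-1}u$ and $\pm(1+|u|^2)^{(p-1)/2}u$, with $1<p\le 5/3$. The mass and the energy,
\begin{equation}\label{cons}
\int_M|u|^2,\qquad \int_M \tfrac12|\nabla u|^2+W(u),
\end{equation}
are conserved. Since $\int|u|^{8/3}\le\|u\|_{L^2}\|u\|_{L^{10/3}}^{5/3}$ and $H^1\subset L^{10/3}$, they bound the $H^1$ norm for both signs of the nonlinearity. This gives global weak solutions. The problem of global regularity asks whether a regular datum produces a solution which stays regular for all time.

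For arbitrary metrics, what is known depends strongly on the dimension $d$. The cubic defocusing equation with $d=2$ goes back to Br\'ezis--Gallou\"et \cite{BG}. Burq--G\'erard--Tzvetkov \cite{BGT1} proved Strichartz estimates with a loss of derivatives, and deduced global regularity for all defocusing polynomial nonlinearities when $d=2$ and for the cubic one when $d=3$. Bounds on the growth of Sobolev norms in these dimensions are given by Planchon--Tzvetkov--Visciglia \cite{PTV}. For $d=4$ we refer to G\'erard--Pierfelice \cite{GP} and to the survey \cite{Ge}.

When $d\ge5$, the local theory of \cite{BGT1} needs more than $(d-1)/2\ge2$ derivatives, far above the level of \eqref{cons}. Better results have relied on a special geometry. There is a global theory on flat tori, see Kwak \cite{Kw}, and a local theory on spheres and their products, see Zhang \cite{Zh} and the references there. On the negative side, it is shown in \cite{BGT3} that on $\mathbb S^6$ the problem is not uniformly well-posed in $H^1$, however close $p$ is to $1$. To our knowledge, global regularity on a general closed manifold of dimension $d\ge 5$ was not known for any $p>1$. We prove it for $d=5$.

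\begin{theorem}\label{th1}
Let $M$ be a closed Riemannian manifold of dimension $5$, and let $F$ be as above. For every $u_0\in H^2(M)$, the problem \eqref{nls} has a unique solution $u\in L^\infty_{\rm loc}(\R;H^2(M))$. It satisfies
\begin{equation}\label{growth}
\log\big(2+\|u(t)\|_{H^2}\big)\le Ce^{C|t|}\log\big(2+\|u_0\|_{H^2}\big),
\end{equation}
where $C$ depends only on $M$, $F$ and a bound for $\|u_0\|_{H^1}$. For $s<2$ and $T>0$, the map $u_0\mapsto u$ is continuous from $H^2$ to $C([-T,T];H^s)$.

If moreover $F$ is $C^\infty$ with bounded second and third derivatives, and $u_0\in C^\infty(M)$, then $u\in C^\infty(\R\times M)$.
\end{theorem}

In particular, smooth solutions of $i\partial_tu+\Delta u=\pm(1+|u|^2)^{1/3}u$ never blow up.

\begin{remark}
The exponent $5/3$ equals $d/(d-2)$, as does the cubic exponent for $d=3$. The role of the dimension can be seen on linear waves of frequency $N$, normalized in $H^1$. A wave packet of diameter $N^{-1/2}$ has amplitude $N^{(d-4)/4}$. This is unbounded for $d=5$, and it prevents a proof by semiclassical Strichartz estimates. A beam of width $N^{-1/2}$ has amplitude $N^{(d-5)/4}$, and two beams with different speeds can lie on the same geodesic. Thus $5$ is the last dimension in which our argument can work. We make no claim about $d\ge6$, about $p>5/3$, or about uniqueness in $H^1$.
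\end{remark}

The proof has three steps. First, following Kato \cite{Ka}, we measure the $H^2$ norm by $\|\partial_tu\|_{L^2}$. The variation of its square is an integral whose density is of size $|u|^{2/3}|\partial_tu|^2$, and which vanishes when $u$ oscillates at a single time frequency. Second, we use this cancellation to reduce matters to interactions between waves with different frequencies. We do so by a normal form, and by an induction on the distance between the frequencies in the spirit of Bourgain--Guth \cite{BoGu}. The third step is a bound for these interactions, which we now state.

Let $\gamma(x)$ be a real symmetric matrix on $\R^5$ with $\gamma-I\in C_0^\infty$ and $|\gamma-I|\le c_0$, where $c_0$ is a small absolute constant. With $D=-i\partial$, we set
$$|\xi|_x^2=\xi\cdot\gamma(x)\xi,\qquad \cH=D\cdot\gamma D,\qquad \cH_0=\sum\gamma^{jk}D_jD_k,\qquad P=D_t+\cH .$$
The \emph{spectrum} of a function is the support of its Fourier transform in $x$. For functions on $J\times\R^5$, where $J$ is a bounded interval, we put
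\begin{align*}
\|a\|_{\cA_N}&=\|a\|_{L^\infty L^2}+N^{-1}\|Pa\|_{L^\infty L^2},\\
\|b\|_{\cB_L}&=L^{-1/2}\|b\|_{L^\infty L^2}+\|b\|_{L^2L^2}+L^{-1}\|Pb\|_{L^2L^2}.
\end{align*}
A finite family of symbols $p_\nu(\xi)$ is \emph{regular at scale $\sigma$ with multiplicity $\m$} if $|\partial^\alpha p_\nu|\lesssim_\alpha\sigma^{-|\alpha|}$ for all $\alpha$, each support has diameter $\lesssim\sigma$, and no point belongs to more than $\m$ supports.

\begin{theorem}\label{th2}
Let $1\le L\le N$, and let $e\in\R^5$ have length $\sigma=\theta N$, with $0<\theta\lesssim1$. Let $(p_\nu)$ and $(q_\nu)$ be regular at scale $\sigma$ with multiplicity $\m$. Assume that
$$\operatorname{supp}p_\nu\subset B(\xi_\nu,c_0\sigma),\qquad \operatorname{supp}q_\nu\subset B(\xi_\nu-e,c_0\sigma),\qquad|\xi_\nu|\lesssim N.$$
Then for every $a$, and every $b$ with spectrum in $\{|\xi|\le2L\}$,
\begin{equation}\label{bil}
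\sum_\nu\int_J\int_{\R^5}|p_\nu(D)a|^{2/3}\,|q_\nu(D)b|^2\lesssim \m\,\theta^{-5/6}L^{2/3}\log(2L)\,\|a\|_{\cA_N}^{2/3}\,\|b\|_{\cB_L}^2 .
\end{equation}
\end{theorem}

Three features of \eqref{bil} will be used. The constant involves the lower frequency $L$, which is what allows dyadic sums to converge, as with the bilinear estimates of \cite{BGT2} and \cite{Ha}. The exponent $5/6$ is less than $1$. Finally, there is only one logarithm.

By the Cauchy--Schwarz inequality, \eqref{bil} gives a bound for products in $L^{4/3}$. This is the limiting exponent in the bilinear restriction theorem of Tao \cite{Ta}, which follows Wolff \cite{Wo} and was extended to variable coefficients by Lee \cite{Le}. The geometric condition \eqref{sign} below is the transversality used in those papers. Our proof replaces their induction on scales by a $TT^*$ argument and a positive commutator in the manner of Mourre \cite{Mo}.

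Sections 2, 3 and 4 carry out the three steps in this order.

\section{The nonlinear analysis}

We identify $\C$ with $\R^2$, with scalar product $(a,b)=\re (a\bar b)$. For a real symmetric $2\times2$ matrix $S$, we write $S[a,b]=(S(-ia),b)$. In this section we derive Theorem~\ref{th1} from the following estimate, which is proved in Section 3.

\begin{theorem}\label{th3}
Let $S(z)$ be the Hessian of a real $C^2$ function on $\C$. Assume that $S$ is bounded, $S(0)=0$ and $|S(z)-S(z')|\lesssim|z-z'|^{2/3}$. Let $T\le1$, $Y\ge2$ and $\phi\in C_0^\infty(\R^5)$. Suppose that $U$ and $f=PU$ satisfy, uniformly on $[0,T]$,
\begin{equation}\label{Ubounds}
\|U\|_{H^1}+\|f\|_{L^2}\lesssim1,\qquad \|U\|_{H^2}+\|f\|_{H^1}+\|\partial_tf\|_{H^{-1}}\lesssim Y .
\end{equation}
Then, with a constant independent of $T$, $Y$ and $\sup|S|$,
\begin{equation}\label{flux}
\Big|\int_0^T\!\!\int_{\R^5}\phi\; S(U)[\cH_0U,\cH_0U]\Big|\lesssim (TY^2+Y)\log Y .
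\end{equation}
\end{theorem}

\subsection{The $H^2$ bound}
Fix a radial $\chi\in C_0^\infty(B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1)$. We use the same letter in every dimension. The functions $F_n(z)=\chi(z/n)F(z)$ are gradients of radial functions, and they satisfy \eqref{hyp} uniformly in $n$. Each of them is globally Lipschitz. Hence the equation with $F_n$ in place of $F$ has a solution $u\in C(\R;H^2)\cap C^1(\R;L^2)$, see \cite[Section 4.3]{CH}. It conserves its mass and energy, so it is bounded in $H^1$ uniformly in $n$ and $t$.

Let $Y=Y(T)=2+\sup_{[0,T]}\|u\|_{H^2}$ and $v=\partial_tu$. By Sobolev's inequality, $F_n(u)$ is bounded in $L^2$ and $F_n'(u)$ is bounded in $L^5$. Therefore $1+\|v\|_{L^2}\approx1+\|u\|_{H^2}$, and
\begin{equation}\label{Fbounds}
\|F_n(u)\|_{H^1}\lesssim Y,\qquad\|\partial_tF_n(u)\|_{H^{-1}}\lesssim\|F_n'(u)v\|_{L^{10/7}}\lesssim Y .
\end{equation}
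Since $i\partial_tv+\Delta v=F_n'(u)v$, we have
$$\frac12\frac d{dt}\|v\|_{L^2}^2=\int_M(F_n'(u)v,iv).$$
Let $\kappa$ be a fixed mollifier on $\C$, and put $S=F_n'*\kappa-(F_n'*\kappa)(0)$. By \eqref{hyp}, $S$ satisfies the assumptions of Theorem~\ref{th3} and $F_n'-S$ is bounded, uniformly in $n$. So we may replace $F_n'$ by $S$ in the last integral, with an error $O(Y^2)$.

Cover $M$ by finitely many charts in each of which $(g^{jk})$ agrees with a matrix $\gamma$ as in the introduction. A partition of unity reduces the integral to terms $\int\phi\,(S(u)v,iv)\,dx$. Let $U=\rho u$, where $\rho$ is a cutoff in the chart equal to $1$ near the support of $\phi$. Then $PU$ is the sum of $-\rho F_n(u)$ and of a first order operator applied to $u$. Thus \eqref{Ubounds} follows from \eqref{Fbounds}. Moreover $\partial_tU+i\cH_0U$ is $O(Y)$ in $H^1\subset L^{10/3}$, and $S(U)$ is bounded in $L^5$. So we may replace $v$ by $-i\cH_0U$, again with an error $O(Y^2)$.

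Theorem~\ref{th3} now gives $Y^2\lesssim Y(0)^2+(TY^2+Y)\log Y$ for $T\le1$. By continuity in $T$,
$$Y(T)\le CY(0)\qquad\text{for }\ T\le c/\log Y(0).$$
After $k$ repetitions the norm is at most $C^kY(0)$, and the elapsed time is at least
$$\sum_{j<k}\frac{c}{\log Y(0)+j\log C}\gtrsim\log\Big(1+\frac k{\log Y(0)}\Big).$$
Negative times are treated in the same way. This proves \eqref{growth} for the truncated equations, uniformly in $n$. By Ascoli's theorem a subsequence converges in $C_{\rm loc}(\R;H^1)$. The limit solves \eqref{nls} and satisfies \eqref{growth}.

\subsection{Uniqueness and smoothness}
Here we follow the three-dimensional argument of \cite{BGT1}, which goes back to Yudovich \cite{Yu} and to \cite{BG}. Let $u\in L^\infty([0,1];H^2)$ be a solution, and let $u=\sum u_N$ be its spectral Littlewood--Paley decomposition. The semiclassical Strichartz estimate of \cite{BGT1} says that $e^{it\Delta}$ maps $L^2$ functions of frequency $\approx N$ boundedly into $L^2(I;L^{10/3})$ when $|I|\lesssim1/N$. Use Duhamel's formula on such intervals, add the results, and apply Bernstein's inequality. We find
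$$\sum_N\|u_N\|_{L^2L^\infty}^2\lesssim\sum_N N^3\big(N\|u_N\|_{L^2L^2}^2+N^{-1}\|F(u)_N\|_{L^2L^2}^2\big)<\infty ,$$
because $F(u)\in L^\infty H^1$. The same holds on any bounded interval of existence. Hence there is $\omega\in L^2_t$, $\omega\ge1$, whose norm is controlled by that of $u$ in $L^\infty H^2$, such that
\begin{equation}\label{logsup}
\|u_{\le R}(t)\|_{L^\infty}\le\omega(t)(\log R)^{1/2},\qquad R\ge2 .
\end{equation}

Let $\tilde u$ be a second solution, choose $\omega$ valid for both, and put $y=\|u-\tilde u\|_{L^2}^2$. Since $\|u_{>R}\|_{L^{10/3}}\lesssim R^{-1}$, and likewise for $\tilde u$,
$$y'\lesssim\int(1+|u|+|\tilde u|)^{2/3}|u-\tilde u|^2\lesssim\omega\, y\log R+R^{-2/3}.$$
Optimizing in $R$ gives $y'\lesssim\omega\, y\log(2+1/y)$. Osgood's lemma yields uniqueness and continuous dependence in $L^2$. Continuity in $H^s$, $s<2$, follows by interpolation.

Finally let $F$ and $u_0$ be as in the last part of the theorem. There is a local smooth solution, and it can be continued as long as $y=2+\|u\|_{H^3}$ is bounded. By uniqueness it coincides with $u$. The Gagliardo--Nirenberg inequalities give $\|F(u)\|_{H^3}\lesssim(1+\|u\|_{L^\infty}^2)y$. We also have $\|u_{>R}\|_{L^\infty}\lesssim R^{-1/2}y$. Taking $R\approx y^2$ in \eqref{logsup}, we get $y'\lesssim\omega^2y\log y$. So $y$ stays bounded on bounded intervals, and Theorem~\ref{th1} follows. \qed

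\section{From bilinear estimates to energy estimates}

In this section we assume Theorem~\ref{th2} and prove Theorem~\ref{th3}. We begin with two facts about Fourier multipliers. The second is the familiar pointwise bound for square functions over cubes of equal size, see \cite{RF}.

\begin{lemma}\label{mult}
Let $(p_\nu)$ be regular at scale $\sigma$ with multiplicity $\m$, and supported in $\{|\xi|\lesssim N\}$, $N\ge1$. Then
\begin{gather}
\sum_\nu\|[P,p_\nu(D)]z\|_{L^2}^2\lesssim\m N^4\sigma^{-2}\|z\|_{L^2}^2,\label{comm}\\
\sum_\nu|p_\nu(D)z(x)|^2\lesssim\m\int\sigma^5\langle\sigma y\rangle^{-8}|z(x-y)|^2dy .\label{sq}
\end{gather}
\end{lemma}

\begin{proof}
On the Fourier side, the kernel of the commutator is a constant multiple of
$$\xi\cdot\widehat{(\gamma-I)}(\xi-\xi')\,\xi'\ \big(p_\nu(\xi')-p_\nu(\xi)\big).$$
It vanishes unless $|\xi|\lesssim N$ or $|\xi'|\lesssim N$. So its norm in $\ell^2_\nu$ is $O(\m^{1/2}N^2\sigma^{-1}\langle\xi-\xi'\rangle^{-6})$, which gives \eqref{comm}.

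Next let $p=\sum c_\nu p_\nu$ with $\sum|c_\nu|^2=1$. Then $\|\partial^\alpha p\|_{L^2}^2\lesssim\m\sigma^{5-2|\alpha|}$, and hence $\int\langle\sigma y\rangle^8|\check p|^2\lesssim\m\sigma^5$. The Cauchy--Schwarz inequality and duality give \eqref{sq}.
\end{proof}

\subsection{Admissible functions}
For dyadic $L\ge1$, let $U_{\le L}=\chi(D/L)U$. Put $U_1=U_{\le1}$, and $U_L=U_{\le L}-U_{\le L/2}$ for $L\ge 2$. Write $U_L=\Delta_LU$. We use the standard commutator bounds
$$\sum_LL^{2s-2}\|[P,\Delta_L]z\|_{L^2}^2\lesssim\|z\|_{H^s}^2\quad(s=0,1,2),\qquad\|[P,\chi(D/L)]z\|_{L^2}\lesssim\|z\|_{H^1}.$$
By \eqref{Ubounds}, $\partial_tU$ is $O(1)$ in $H^{-1}$ and $O(Y)$ in $L^2$. Consequently, at each time,
\begin{equation}\label{dyad}
L^2\|U_L\|_{L^2}+L\|PU_L\|_{L^2}+\|\partial_tU_L\|_{L^2}\lesssim\min(L,Y).
\end{equation}
Define
$$c_L=L^2\|U_L\|_{\cB_L}+\|\partial_tU_L\|_{\cB_L},\qquad d_N=\sum_{L\le N}(L/N)^{1/3}c_L,\qquad \cE_N=d_N^2\log Y .$$
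The $L^\infty L^2$ terms contribute $O(\sum L^{-1}\min(L,Y)^2)=O(Y)$ to $\sum c_L^2$. The other terms contribute $O(TY^2)$, by \eqref{Ubounds} and the commutator bounds. Hence
\begin{equation}\label{sumE}
\sum_N\cE_N\lesssim(TY^2+Y)\log Y .
\end{equation}

From now on $N\ge128$ is a fixed dyadic number. We set
$$\varepsilon_N=\min\big(1,(Y/N)^{1/2}\big),\qquad h=N^{-2},\qquad A=U_{\le N/128},\qquad\delta_sA(t)=A(t)-A(t-s).$$
Note that $\varepsilon_N^{2/3}\log(2N)\lesssim\log Y$.

\begin{definition}
A function $z$ on $[0,T]\times\R^5$, or on $[h,T]\times\R^5$, is admissible if
\begin{enumerate}
\item[(i)] $\|z\|_{\cA_N}\lesssim\varepsilon_N/N$, and
\item[(ii)] $z=\sum_{L\le N}z_L$, where $z_L$ has spectrum in $\{|\xi|\le2L\}$ and $\|z_L\|_{\cB_L}\lesssim N^{-2}c_L$.
\end{enumerate}
\end{definition}

By \eqref{comm}, admissibility is preserved by $p(D)$ when $p$ is regular at scale $N$. The following functions are admissible:
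$$U_L\quad(N/128\le L\le N),\qquad N^{-2}D_jD_kU_{\le L}\quad(L\le N),\qquad\delta_sA\quad(0\le s\le h).$$
Indeed, (ii) follows from the definition of $c_L$, using \eqref{comm} in the second case and the formula $\delta_sU_L=\int_0^s\partial_tU_L(\cdot-s')ds'$ in the third. Property (i) follows from \eqref{dyad}, \eqref{comm} and the bound $\sum_{L\le N}\min(L,Y)\lesssim N\varepsilon_N$, except for the term $P\delta_sA$. For this term we note that $\|PA\|_{L^2}\lesssim1$ and $\|\partial_tPA\|_{L^2}\lesssim NY$, so that $\|P\delta_sA\|_{L^2}\lesssim\min(1,Y/N)$.

Put $\cR z=\partial_tz+i\cH_0z$. It is the sum of $iPz$ and of a first order operator applied to $z$. By (ii), every admissible $z$ satisfies
\begin{equation}\label{crude}
\|z\|_{L^\infty L^2}\lesssim N^{-3/2}d_N,\qquad\|z\|_{L^2H^1}+\|\cR z\|_{L^2L^2}\lesssim N^{-1}d_N .
\end{equation}

\begin{lemma}\label{sep}
Let $z,z'$ be admissible, with spectra at distance $\gtrsim N$ from each other. Then for all $y\in\R^5$,
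$$N^4\iint|z(t,x+y)|^{2/3}|z'(t,x)|^2\lesssim(1+N|y|)^{2/3}\,\cE_N .$$
\end{lemma}

\begin{proof}
Since $\gamma-\gamma(\cdot+y)=O(|y|)$ and $z$ has spectrum in $\{|\xi|\le 2N\}$, the translate of $z$ has norm $O((1+N|y|)\varepsilon_N/N)$ in $\cA_N$. Cover the two spectra by $O(1)$ balls of radius $cN$ with $c$ small, and take subordinate partitions of unity. For each pair of balls, apply Theorem~\ref{th2} with $\theta\approx1$ and $b=z'_L$. Then add the pieces $z'_L$ by Minkowski's inequality. This produces the factor $\big(\sum_{L\le N} L^{1/3}N^{-2}c_L\big)^2=N^{2/3-4}d_N^2$, and the lemma follows.
\end{proof}

\subsection{The case of separated frequencies}
A real symmetric matrix acts on $\C$ as $a\mapsto\alpha a+\alpha'\bar a$ with $\alpha$ real. Hence
$$S(z)[a,a]=\re\big(G(z)a^2\big),$$
where $G(0)=0$ and $G$ is H\"older continuous of order $2/3$. Let $\Phi(Z)=\re(G(Z)(\cH_0Z)^2)$. As $G$ is bounded, $\iint\phi\,\Phi(U_{\le N})$ converges to the integral in \eqref{flux}. Also $\iint\phi\,\Phi(U_{\le64})=O(1)$. In view of \eqref{sumE}, it is enough to prove that
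\begin{equation}\label{goal}
\Big|\iint\phi\,\big(\Phi(U_{\le N})-\Phi(U_{\le N/2})\big)\Big|\lesssim\cE_N .
\end{equation}

At a given point $(t,x)$, consider $R(X_1,X_2)=\re\big((G(A+X_1)-G(A))X_2^2\big)$. Uniformly in the value of $A$,
\begin{equation}\label{holder}
R(0)=0,\qquad|R(X)-R(X')|\lesssim|X-X'|^{2/3}(|X|+|X'|)^2 .
\end{equation}
Write $\vec Z=(Z,N^{-2}\cH_0Z)$, and put
$$B=U_{\le N}-U_{\le N/32},\qquad B'=B-U_N,\qquad X_0=\big(U_{\le N/32}-A,\ N^{-2}\cH_0U_{\le N/32}\big).$$
Then
\begin{equation}\label{split}
\begin{split}
\Phi(U_{\le N})-\Phi(U_{\le N/2})={}&\re\big(G(A)\,\cH_0U_N\;\cH_0(U_{\le N}+U_{\le N/2})\big)\\
&+N^4\big(R(X_0+\vec B)-R(X_0+\vec B')\big).
\end{split}
\end{equation}
Let us delete $X_0$ from the second line. The error is a second difference of $R$. Applying \eqref{holder} in either increment, we bound it by a constant times
$$N^4\min(|X_0|,|\vec U_N|)^{2/3}\Big(|X_0|^2+\sum_{N/16\le L\le N}|\vec U_L|^2\Big).$$
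Replace the minimum by $|X_0|$ in the terms with $L\ge N/4$, and by $|\vec U_N|$ in the others. Each product is then bounded by finitely many terms $|z|^{2/3}|z'|^2$ to which Lemma~\ref{sep} applies. So the integral of the error is $O(\cE_N)$.

There remain the first line of \eqref{split}, which is treated in the next lemma, and the terms $N^4R(\vec B)$ and $N^4R(\vec B')$, which are treated in Proposition~\ref{diag}.

\begin{lemma}\label{nf}
Let $z,z'$ be admissible, the spectrum of $z$ being contained in $\{N/2\le|\xi|\le2N\}$. If $\phi_1(x)$ is bounded, then $N^4\big|\iint\phi_1G(A)zz'\big|\lesssim\cE_N$.
\end{lemma}

\begin{proof}
We first claim that, for $0\le s\le h$,
\begin{equation}\label{mixed}
N^4\int_h^T\!\!\int|\delta_sA|^{2/3}|z||z'|\lesssim\cE_N .
\end{equation}
Write $z'=z_1+z_2$ with $z_1=\chi(8D/N)z'$, and put $X=|\delta_sA|+|z_1|$. The integrand is at most
$$|\delta_sA|^{2/3}(|z|^2+|z_2|^2)+X^{2/3}|z|^2+|z|^{2/3}X^2 ,$$
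and Lemma~\ref{sep} applies to every term.

By the inequalities of Bernstein and Sobolev, $\|G(A)\|_{L^\infty}\lesssim N$ and $\|G(A)\|_{L^5}\lesssim1$. By \eqref{crude}, the times $t\le h$ contribute $O(d_N^2)$. For $t\ge h$, let
$$\overline G(t)=\frac1h\int_0^hG(A(t-s))\,ds,\qquad\text{so that}\quad|\partial_t\overline G|\lesssim N^2|\delta_hA|^{2/3}.$$
By \eqref{mixed}, we may replace $G(A)$ by $\overline G$.

We now write $zz'$ as a time derivative. On the product of the two spectra, a Fourier series expansion gives
$$\frac{N^2}{|\xi|_x^2+|\xi'|_x^2}=\sum_nb_n(x)p_n(\xi)p_n'(\xi').$$
Here $p_n,p_n'$ are regular at scale $N$ with constants of polynomial growth in $n$, and $\|b_n\|_{L^\infty}$ decreases rapidly. Let $z_n=p_n(D)z$ and $z_n'=p_n'(D)z'$. Then
$$-iN^2zz'=\sum_nb_n\big(\partial_t(z_nz_n')-z_n'\,\cR z_n-z_n\,\cR z_n'\big).$$
Multiply by $N^2\phi_1\overline G$ and integrate. The terms containing $\cR$ are $O(d_N^2)$, by \eqref{crude} and H\"older's inequality with exponents $5,10/3,2$. In the first term, integrate by parts in $t$. The boundary terms are $O(N^2\cdot N\cdot N^{-3}d_N^2)$, and the remaining integral is bounded by \eqref{mixed}.
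\end{proof}

\subsection{The case of comparable frequencies}
Put $\Sigma(A,Z)=S(A+Z)-S(A)$. For a real function $\lambda(x)$, let
$$I_\lambda(Z)=\iint\phi\;\Sigma(A,Z)\big[\cH_0Z,(\cH_0-\lambda)Z\big].$$

\begin{proposition}\label{diag}
We have $|I_0(B)|+|I_0(B')|\lesssim\cE_N$.
\end{proposition}

If $Z$ has its spectrum within distance $\theta N$ of a point $\xi_0$, the choice $\lambda=|\xi_0|_x^2$ gains a factor $\theta$. A change of $\lambda$ modifies the integrand essentially by a time derivative. In order to localize the spectrum inside the nonlinear expression $I_\lambda$, we use an inclusion--exclusion formula.

Fix an integer $l\ge\sqrt5/c_0$. A \emph{block} $Q\subset\Z^5$ is a product of five intervals, each with $2l$ or $2l+1$ elements. Its sign is $\epsilon_Q=(-1)^j$, where $j$ is the number of factors with $2l$ elements.

\begin{lemma}\label{blocks}
Let $R:\C^3\to\R$ satisfy \eqref{holder}, and let $(X_n)_{n\in\Z^5}$ have at most $K'$ nonzero terms. Then
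$$\Big|R\Big(\sum_nX_n\Big)-\sum_Q\epsilon_QR\Big(\sum_{n\in Q}X_n\Big)\Big|\lesssim_{K'}\sum_{|n-n'|_\infty>l}|X_n|^{2/3}|X_{n'}|^2 .$$
\end{lemma}

\begin{proof}
Choose $n'$ with $|X_{n'}|$ maximal, and let $Q_0=\{|n-n'|_\infty\le l\}$. By \eqref{holder}, replacing $X_n$ by $0$ for $n\notin Q_0$ causes an acceptable error. After this, we claim that the left side vanishes. It suffices to see that, for $\emptyset\ne E\subset Q_0$, the sum of $\epsilon_Q$ over the blocks with $Q\cap Q_0=E$ is $1$ if $E=Q_0$ and $0$ otherwise. This sum factors over the five coordinates. In one coordinate, the whole interval is obtained once, from an interval of length $2l+1$. Each proper initial or final segment is obtained once from each of the two lengths. No other set occurs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{diag}]
We treat $B$; the proof for $B'$ is identical. The function $B$ is admissible, its spectrum lies in $\{N/32\le|\xi|\le2N\}$, and $\|B\|_{\cB_N}\lesssim N^{-2}d_N$.

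\smallskip\noindent
\emph{The decomposition.} Let $K$ be a large constant, $\theta_k=K^{-k}$ and $\sigma_k=\theta_kN$. Take a nonnegative $\pi\in C_0^\infty((-1,1)^5)$ whose integer translates add up to $1$. Put
$$\pi_{k,n}(\xi)=\pi(\xi/\sigma_k-n),\qquad\pi_{k,Q}=\sum_{n\in Q}\pi_{k,n}.$$
A \emph{node of depth $k$} is a sequence of blocks $\nu=(Q_1,\dots,Q_k)$ for which
$$m_\nu(\xi)=\chi(\xi/2N)\prod_{j=1}^k\pi_{j,Q_j}(\xi)$$
is not identically zero. The $m_\nu$ of depth $k$ are regular at scale $\sigma_k$, uniformly in $k$, because the factors are bounded by $1$ and their scales decrease geometrically. Their multiplicity is at most $C_0^k$, where $C_0$ depends only on $l$. We fix $K$ with $K^{1/6}\ge2C_0$. Implicit constants may now depend on $K$, but not on $k$.

Choose $\xi_\nu\in\operatorname{supp}m_\nu$, with $\xi_\nu=0$ at depth $0$. Set
$$\lambda_\nu(x)=|\xi_\nu|_x^2,\qquad B_\nu=m_\nu(D)B,\qquad J_k=\sum_{\text{depth}\,\nu=k}|I_{\lambda_\nu}(B_\nu)|.$$
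Thus $J_0=|I_0(B)|$. Since $\|B\|_{L^2}\lesssim1/N$, Bernstein's inequality gives, at depth $k$,
\begin{equation}\label{bern}
\|B_\nu\|_{L^\infty}^{2/3}\lesssim\theta_k^{5/3}N .
\end{equation}
It follows that $J_k\lesssim C_0^k\theta_k^{8/3}Nd_N^2$, which tends to $0$ as $k\to\infty$. By the choice of $K$, it is therefore enough to show that
\begin{equation}\label{step}
J_k\le J_{k+1}+O\big(C_0^k\theta_k^{1/6}\cE_N\big).
\end{equation}
Below we write $\theta=\theta_k$ and $\m=C_0^k$.

\smallskip\noindent
\emph{Splitting the spectrum.} Let $\nu$ have depth $k$. For $Z=\pi_{k+1,n}(D)B_\nu$, put
$$X_{\nu,n}=\Big(Z,\ \frac{\cH_0Z}{N^2},\ \frac{(\cH_0-\lambda_\nu)Z}{\theta N^2}\Big).$$
Apply Lemma~\ref{blocks} at each point to $R(X)=\Sigma(A,X_1)[X_2,X_3]$. We obtain
$$|I_{\lambda_\nu}(B_\nu)|\le\sum_Q|I_{\lambda_\nu}(B_{(\nu,Q)})|+C\theta N^4\sum_{|n-n'|_\infty>l}\iint|X_{\nu,n}|^{2/3}|X_{\nu,n'}|^2 .$$
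Now $\cH_0-\lambda_\nu=\sum\gamma^{ij}(x)(D_iD_j-\xi_{\nu,i}\xi_{\nu,j})$. So $|X_{\nu,n}|$ is bounded by $O(1)$ terms $|p_{\nu,n}(D)B|$. The families $(p_{\nu,n})$ are regular at scale $\sigma_k$ with multiplicity $O(\m)$, and $p_{\nu,n}$ is supported in $B(\sigma_{k+1}n,\sqrt5\,\sigma_{k+1})$.

Only $O(1)$ values of $n-n'$ occur. For each of them, our choice of $l$ allows us to apply Theorem~\ref{th2} with $e=\sigma_{k+1}(n-n')$ and $L=N$. After summation over $\nu$, the last term is thus $O(\m\,\theta^{1-5/6}\cE_N)$.

\smallskip\noindent
\emph{Changing $\lambda$.} Now let $\nu$ have depth $k+1$, and let $\mu_\nu$ be the difference between $\lambda_\nu$ and the function attached to the parent of $\nu$. It is independent of $t$, and $|\mu_\nu|\lesssim\theta N^2$. To obtain \eqref{step} we have to bound
\begin{equation}\label{change}
\sum_\nu\Big|\iint\phi\,\mu_\nu\,\big(\Sigma(A,B_\nu)(-i\cH_0B_\nu),B_\nu\big)\Big| .
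\end{equation}
By \eqref{bern} and \eqref{crude}, the times $t\le h$ contribute $O(\m\theta^{8/3}d_N^2)$. For $t\ge h$, combine \eqref{sq} with Lemma~\ref{sep}. Since $\int\sigma_k^5\langle\sigma_ky\rangle^{-8}(1+N|y|)^{2/3}dy\lesssim\theta^{-2/3}$, we get, for $0\le s\le h$,
\begin{equation}\label{freeze}
\theta N^4\sum_\nu\int_h^T\!\!\int|\delta_sA|^{2/3}|\vec B_\nu|^2\lesssim\m\,\theta^{1/3}\cE_N .
\end{equation}
So in \eqref{change} we may replace $A(t)$ by $A(t-s)$ and average over $s\in[0,h]$.

Next we replace $-i\cH_0B_\nu$ by $\partial_tB_\nu$. By \eqref{comm},
$$\sum_\nu\|\cR B_\nu\|_{L^2L^2}^2\lesssim\m\,\theta^{-2}N^{-2}d_N^2,\qquad\sum_\nu\|B_\nu\|_{L^2L^2}^2\lesssim\m N^{-4}d_N^2 .$$
Together with \eqref{bern}, this shows that the error is $O(\m\theta^{5/3}d_N^2)$.

Finally, introduce
$$\Gamma(A,Z)=\int_0^1\big(\Sigma(A,\rho Z)Z,Z\big)\,\rho\,d\rho .$$
As $\Sigma(A,\cdot)$ is a Hessian, $\nabla_Z\Gamma=\Sigma(A,Z)Z$. Hence, with $Z=B_\nu(t)$,
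\begin{multline*}
\frac1h\int_0^h\big(\Sigma(A(t-s),Z)\partial_tZ,Z\big)ds\\
=\partial_t\Big(\frac1h\int_0^h\Gamma(A(t-s),Z)\,ds\Big)-\frac{\Gamma(A(t),Z)-\Gamma(A(t-h),Z)}h .
\end{multline*}
The last quotient is $O(N^2|\delta_hA|^{2/3}|Z|^2)$, and it is handled by \eqref{freeze}. Since $|\Gamma|\lesssim|Z|^{8/3}$, the time derivative contributes boundary terms of total size $O(\m\theta^{8/3}d_N^2)$. This proves \eqref{step}.
\end{proof}

We have now established \eqref{goal}, and with it Theorem~\ref{th3}.

\section{Weighted bilinear estimates}

It remains to prove Theorem~\ref{th2}. We normalize $\|a\|_{\cA_N}=1$. We extend $a$ to all times by solving $Pa=0$ outside $J$, and we put $a_\nu=p_\nu(D)a$.

\subsection{Reduction to an oscillatory kernel}
Let $\psi=\chi(D/2L)$, so that $\psi b=b$. It suffices to prove that, on intervals $I$ of length at most $c_1/L$,
\begin{equation}\label{free}
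\sum_\nu\int_I\!\int|a_\nu|^{2/3}\,|q_\nu(D)\psi e^{-it\cH}b_0|^2\lesssim\m\,\theta^{-5/6}L^{-1/3}\log(2L)\,\|b_0\|_{L^2}^2 .
\end{equation}
Here $c_1$ is a small constant, which may depend on $\gamma$ and on the implicit constants in the hypotheses. Indeed, cut $J$ into intervals $I$ of length $c_1/L$ and one shorter interval, and let $t_I\in I$ minimize $\|b(t)\|_{L^2}$. By Duhamel's formula and Minkowski's inequality, \eqref{free} holds for $b$ with $\|b(t_I)\|_{L^2}+\|Pb\|_{L^1(I;L^2)}$ in place of $\|b_0\|_{L^2}$. The squares of these numbers add up to $O(L\|b\|_{\cB_L}^2)$, and \eqref{bil} follows.

Let $\cW$ be multiplication by $(|a_\nu|)$ on $L^2(\R^6;\ell^2)$. By the $TT^*$ argument, \eqref{free} is a bound for $\cW^{1/3}\cK\cW^{1/3}$ restricted to $I$, where $\cK$ is convolution in time with the matrix
$$q_\nu(D)\,\psi e^{-i\tau\cH}\psi\,\overline{q_{\nu'}}(D).$$
Split $\cK$ smoothly into $O(\log 2L)$ pieces $\cK_r$. One is supported in $|\tau|\le2r$ with $r=L^{-2}$. The others are supported in $r/2\le\pm\tau\le2r$, with $L^{-2}<r\le 2c_1/L$. Taking adjoints, we need only consider the plus sign. Clearly $\|\cK_r\|\lesssim\m r$. We shall prove that
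\begin{equation}\label{WKW}
\|\cW\cK_r\cW\|\lesssim\m\,r^{-3/2}(\theta^5L^2r)^{-1/2}.
\end{equation}
The three lines theorem, applied to $\cW^\zeta\cK_r\cW^\zeta$, then gives
$$\|\cW^{1/3}\cK_r\cW^{1/3}\|\lesssim\m\,r^{2/3}\big(r^{-2}L^{-1}\theta^{-5/2}\big)^{1/3}=\m\,\theta^{-5/6}L^{-1/3}.$$
Summing over $r$, we get \eqref{free}.

The kernel $K(\tau,x,y)$ of $\psi e^{-i\tau\cH}\psi$ is $O(L^5)$. For $L^{-2}\lesssim\tau\lesssim c_1/L$ it has the classical form
\begin{equation}\label{wkb}
K=\tau^{-5/2}\Big(e^{i\varphi}k+O\big((L^2\tau)^{-1}\big)\Big),\qquad\varphi=\frac{d(x,y)^2}{4\tau}.
\end{equation}
Here $d$ is the distance of the metric $\gamma^{-1}$. The amplitude $k$ is smooth and bounded, it is supported in $|x-y|\lesssim L\tau$, and $\tau|\partial_\tau k|+L\tau|\nabla_{x,y}k|\lesssim1$. To obtain \eqref{wkb}, one starts from the WKB parametrix (see \cite[Section 2]{BGT1}). It writes $K$, up to $O(L^{-\infty})$, as $L^5$ times an oscillatory integral with large parameter $L^2\tau$. The phase of this integral is nondegenerate and depends smoothly on $L\tau$, $x$ and $(x-y)/L\tau$. Formula \eqref{wkb} is the first term of the stationary phase expansion.

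Write $z=(t,x)$, $z'=(s,y)$, $\tau=t-s$, and set
$$\ell=Lr,\qquad\lambda=N/\ell,\qquad\beta=\lambda/\theta,\qquad[a]=\|a\|_{L^2(\R^6)}+\beta^{-1}\|Pa\|_{L^2(\R^6)} .$$
Note that $N+1/r\lesssim\lambda\lesssim\beta$. Since $\cK_r$ is supported in $|\tau|\le2r$, it suffices to prove \eqref{WKW} after multiplying all the $a_\nu$ by a smooth cutoff to one time interval of length $O(r)$. By \eqref{comm}, we then have
\begin{equation}\label{suma}
\sum_\nu[a_\nu]^2\lesssim\m r .
\end{equation}
So it is enough to show that the entry $(\nu,\nu')$ of $\cW\cK_r\cW$ has norm
\begin{equation}\label{entry}
\lesssim r^{-5/2}(\theta^5L^2r)^{-1/2}\,[a_\nu]\,[a_{\nu'}] .
\end{equation}
The kernels of the entries of $\cK_r$ are $O(r^{-5/2})$. Thus the Hilbert--Schmidt bound gives \eqref{entry} if $\theta^5L^2r\le C_1$. We may therefore assume that
\begin{equation}\label{large}
\theta^5L^2r\ge C_1,
\end{equation}
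where $C_1$ is a large constant, chosen last.

We say that a function $\Psi(z,z')$ has \emph{size} $\Lambda$ if $|\partial_{t,s}^j\partial_{x,y}^\alpha\Psi|\lesssim\Lambda r^{-j}\ell^{-|\alpha|}$ for all $j,\alpha$. Multiply $\varphi$ by a cutoff equal to $1$ near the set
$$\Omega_0=\{r/4\le\tau\le4r,\ |x-y|\le C\ell\},$$
with $C$ large. It becomes a globally defined real function of size $L\ell$, still denoted by $\varphi$. Let
$$\eta=\nabla_x\varphi,\qquad\eta'=-\nabla_y\varphi .$$
Write $q_\nu(D)$ and $\overline{q_{\nu'}}(D)$ as convolutions, and use Taylor's formula for $\varphi$ and $k$. The kernel of the entry $(\nu,\nu')$ of $\cK_r$ becomes
$$r^{-5/2}\Big(e^{i\varphi}k_1+O\Big(\frac1{L^2r}+\frac1{\sigma^2r}+\frac1{\sigma\ell}\Big)\Big).$$
Here $k_1$ is the product of $k\,q_\nu(\eta)\overline{q_{\nu'}}(\eta')$ and of a smooth cutoff in $\tau/r$. The error is $O(r^{-5/2}(\theta^2L^2r)^{-1})$, so by the Hilbert--Schmidt bound it satisfies \eqref{entry}.

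Write $\xi=\xi_\nu$ and $\xi'=\xi_{\nu'}$, and define
$$\Omega=\Omega_0\cap\big\{|\xi-\eta-e|\le2c_0\sigma,\ \ |\xi'-\eta'-e|\le2c_0\sigma\big\}.$$
There is a smooth function $\zeta$ with values in $[0,1]$, supported in $\Omega$ and equal to $1$ on the support of $k_1$, such that
\begin{equation}\label{amp}
|\partial_{t,s}k_1|+N|\nabla_{x,y}k_1|+|\partial_{t,s}\zeta|+N|\nabla_{x,y}\zeta|\lesssim\lambda+\frac N{\sigma r}\lesssim\beta .
\end{equation}
Unimodular factors do not change the operator norm. Hence \eqref{entry}, and with it Theorem~\ref{th2}, will follow from the next statement.

\begin{proposition}\label{osc}
Assume \eqref{large}. Let $a$ and $a'$ have spectra in $B(\xi,c_0\sigma)$ and $B(\xi',c_0\sigma)$ respectively, and let $\|f\|_{L^2(\R^6)}=1$. Then
$$\int|a(z)|^2\,\Big|\int e^{i\varphi(z,z')}k_1(z,z')f(z')\overline{a'(z')}\,dz'\Big|^2dz\lesssim\frac{[a]^2[a']^2}{\theta^5L^2r}.$$
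\end{proposition}

\subsection{A commutator lemma}
The following abstract fact will produce a bounded function which is monotone along the rays of $a$.

\begin{lemma}\label{mourre}
Let $P'$ be self-adjoint on a Hilbert space, and let $\mu_0>0$. For a vector $G$, put
$$\Theta=\int_{\mu_0}^\infty\arctan(P'/\mu)\,\frac{\mu_0\,d\mu}{\mu^2},\qquad w_\mu=(P'-i\mu)^{-1}G,\qquad n=\mu_0\int_{\mu_0}^\infty\|w_\mu\|^2\frac{d\mu}\mu .$$
Let $\Psi$ be a bounded operator such that $\mathcal C=i[P',\Psi]$ and $[P',\mathcal C]$ are bounded. Then
$$\langle i[\Theta,\Psi]G,G\rangle=\mu_0\int_{\mu_0}^\infty\langle\mathcal Cw_\mu,w_\mu\rangle\frac{d\mu}\mu+O\big(\mu_0^{-1}\|[P',\mathcal C]\|\,n\big).$$
\end{lemma}

\begin{proof}
Let $R_\pm=(P'\pm i\mu)^{-1}$. Then $\|R_\pm\|\le1/\mu$ and $\|R_\pm G\|=\|w_\mu\|$. From the strongly convergent integral $\arctan(P'/\mu_1)=\frac12\int_{\mu_1}^\infty(R_++R_-)d\mu$ we get
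$$i[\arctan(P'/\mu_1),\Psi]=-\frac12\sum_\pm\int_{\mu_1}^\infty R_\pm\mathcal CR_\pm\,d\mu .$$
We use the identities
$$\mathcal CR_\pm=R_\pm\mathcal C+R_\pm[P',\mathcal C]R_\pm,\qquad-\frac12\sum_\pm\int_{\mu_1}^\infty R_\pm^2\,d\mu=\mu_1(P'+i\mu_1)^{-1}(P'-i\mu_1)^{-1}.$$
Move $\mathcal C$ to the right by the first, integrate by the second, and move $\mathcal C$ back across $(P'-i\mu_1)^{-1}$. The quadratic form of the commutator at $G$ is then
$$\mu_1\langle\mathcal Cw_{\mu_1},w_{\mu_1}\rangle+\|[P',\mathcal C]\|\;O\Big(\|w_{\mu_1}\|^2+\int_{\mu_1}^\infty\|w_\mu\|^2\frac{d\mu}\mu\Big).$$
It remains to integrate against the probability measure $\mu_0\mu_1^{-2}d\mu_1$ on $[\mu_0,\infty)$.
\end{proof}

\subsection{Proof of Proposition \ref{osc}}
In this proof the letter $C$ denotes absolute constants, independent of $c_0$ and $\gamma$. We set $\mu_0=C_2\beta/\theta$. The constants are chosen in the order $c_0$, $c_1$, $C_2$, $C_1$. The waves $a$ and $a'$ travel along the vector fields
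$$V=\partial_t+2\gamma(x)\xi\cdot\nabla_x,\qquad V'=\partial_s+2\gamma(y)\xi'\cdot\nabla_y .$$

\smallskip\noindent
\emph{Step 1: the geometry.} On $\Omega$, the eikonal equations $\partial_t\varphi=-|\eta|_x^2$ and $\partial_s\varphi=|\eta'|_y^2$ give
$$V\varphi=|\xi|_x^2-|\xi-\eta|_x^2,\qquad V'\varphi=|\xi'-\eta'|_y^2-|\xi'|_y^2 .$$
Differentiating, we find
\begin{gather*}
\nabla_yV\varphi=2\varphi''_{yx}\gamma(x)(\xi-\eta),\qquad V'\nabla_x\varphi=2\varphi''_{xy}\gamma(y)(\xi'-\eta'),\\
V'V\varphi=4\,\gamma(x)(\xi-\eta)\cdot\varphi''_{xy}\,\gamma(y)(\xi'-\eta').
\end{gather*}
If $c_1$ is small, then $|2\tau\varphi''_{xy}+I|\le Cc_0$ on $\Omega$. Both $\xi-\eta$ and $\xi'-\eta'$ are within $2c_0\sigma$ of $e$. Hence, for $c_0$ small,
\begin{equation}\label{sign}
V'V\varphi\le-\frac{\sigma^2}{4r}\qquad\text{on }\Omega .
\end{equation}
Let $X$ be one of the fields $V,\sigma\partial_{x_1},\dots,\sigma\partial_{x_5}$, and let $\Psi=X\varphi$. Then $\Psi$ has size $LN$, and the formulas above give
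\begin{equation}\label{onOmega}
|V'\Psi|\le\frac{C\sigma^2}r,\qquad|\nabla_y\Psi|\le\frac{C\sigma}r\qquad\text{on }\Omega .
\end{equation}
From the size of $\Psi$ and \eqref{large}, we have everywhere
\begin{equation}\label{offOmega}
|V'\Psi|\lesssim\frac{N^2}r,\qquad|\nabla_y\Psi|\lesssim\frac Nr,\qquad|\nabla_y^2\Psi|\lesssim\frac N{r\ell}\lesssim\frac{\sigma^2}{C_1r}.
\end{equation}

\smallskip\noindent
\emph{Step 2: a first order equation for $a'$.} On $L^2(\R^6_{z'})$, define
\begin{gather*}
\Xi=(D_y-\xi')\,\chi\Big(\frac{D_y-\xi'}{c_0\sigma}\Big),\qquad E=\Xi\cdot\gamma\,\Xi,\\
P'=D_s+D_y\cdot\gamma\xi'+\gamma\xi'\cdot D_y-|\xi'|_y^2+E .
\end{gather*}
The operator $P'$ is self-adjoint, being a bounded perturbation of the generator of the flow of $V'$. It is obtained from $P$ by truncating the part which is quadratic in $D_y-\xi'$. We have
$$(P-P')a'=\sum_{j,k}\big[D_j-\xi_j'-\Xi_j,\gamma^{jk}\big](D_k-\xi_k')a',$$
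and these commutators are $O(1)$ because the symbols are uniformly Lipschitz. Therefore
\begin{equation}\label{Pa}
\|P'a'\|\lesssim\beta\,[a'].
\end{equation}

Fix $z$, and regard $\zeta$ and $\Psi$ as multiplication operators in $z'$. The convolution kernel of $\Xi$ has first absolute moment at most $C$, and second absolute moment $O(1/\sigma)$. Also $\|\Xi\|\le2c_0\sigma$. With \eqref{amp}, this gives
\begin{equation}\label{Pzeta}
\|[P',\zeta]\|\lesssim\beta .
\end{equation}
Next, $\mathcal C=i[P',\Psi]=V'\Psi+i[E,\Psi]$. By Taylor's formula,
$$\|[\Xi,\Psi]w\|\le C\|w\nabla_y\Psi\|+O\big(\sigma^{-1}\|\nabla_y^2\Psi\|_{L^\infty}\big)\|w\| .$$
Using \eqref{offOmega}, we deduce that
\begin{equation}\label{Ecomm}
|\langle[E,\Psi]w,w\rangle|\le Cc_0\sigma\|w\|\,\|w\nabla_y\Psi\|+O\Big(\frac{\sigma^2}{C_1r}\Big)\|w\|^2 .
\end{equation}

We also need the second commutator:
\begin{equation}\label{second}
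\|[P',\mathcal C]\|\lesssim LN\lambda^2=\frac{\mu_0\,\sigma^2}{C_2\,r}.
\end{equation}
For the part $V'\Psi$ of $\mathcal C$, which has size $LN\lambda$, this is proved like \eqref{Pzeta}. For the part $[E,\Psi]$, conjugate by $e^{i\xi'\cdot y}$ and use the Weyl calculus \cite[Chapter 4]{Zw}, with scale $\ell$ in $y$ and scale $\sigma$ in the dual variable $\omega$. This is allowed because $\sigma\ell\ge1$ by \eqref{large}. In this calculus, the symbol of $P'-D_s$ has an $\omega$-gradient of order $N$ and a $y$-gradient of order $N^2\langle\omega/\sigma\rangle$. The symbol of $[E,\Psi]$ is of order $LN\sigma/\ell$ and decreases rapidly in $\omega/\sigma$. By the Calder\'on--Vaillancourt theorem,
$$\|[P',[E,\Psi]]\|\lesssim\frac{LN\sigma}\ell\Big(\frac1r+\frac N\ell+\frac{N^2}\sigma\Big)\lesssim LN\lambda^2 .$$

\smallskip\noindent
\emph{Step 3: a monotone function.} Put $G_z=e^{i\varphi(z,\cdot)}k_1(z,\cdot)f$, so that $\|G_z\|\lesssim1$. Let $\Theta$, $w_\mu$ and $n=n(z)$ be given by Lemma~\ref{mourre} with $G=G_z$. The inner integral in the proposition is
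$$\langle G_z,a'\rangle=\langle w_\mu,(P'+i\mu)a'\rangle .$$
By \eqref{Pa}, it is $O(\mu[a']\|w_\mu\|)$ for every $\mu\ge\mu_0$. Hence
\begin{equation}\label{inner}
|\langle G_z,a'\rangle|^2\lesssim\mu_0\,[a']^2\,n(z).
\end{equation}

Since $(1-\zeta)G_z=0$, we have $(1-\zeta)w_\mu=-(P'-i\mu)^{-1}[P',\zeta]w_\mu$. Let $\Omega_z=\{z':(z,z')\in\Omega\}$. By \eqref{Pzeta},
\begin{equation}\label{outside}
\|w_\mu\|_{L^2(\R^6\setminus\Omega_z)}\lesssim\frac\theta{C_2}\,\|w_\mu\|,\qquad\mu\ge\mu_0 .
\end{equation}
This factor $\theta=\sigma/N$ makes up for the difference between \eqref{onOmega} and \eqref{offOmega}. Combining \eqref{onOmega}, \eqref{offOmega}, \eqref{Ecomm} and \eqref{outside}, we obtain
\begin{equation}\label{form}
\Big|\langle\mathcal Cw_\mu,w_\mu\rangle-\int_{\Omega_z}V'\Psi\,|w_\mu|^2\Big|\le\big(Cc_0+O(C_2^{-1})+O(C_1^{-1})\big)\frac{\sigma^2}r\|w_\mu\|^2 .
\end{equation}

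Now consider the bounded real function $\Lambda(z)=\langle\Theta G_z,G_z\rangle$. By \eqref{amp},
$$X\Lambda=\langle i[\Theta,X\varphi]G_z,G_z\rangle+O(\beta).$$
Apply Lemma~\ref{mourre}, together with \eqref{second} and \eqref{form}. Take $c_0$ small, and then $C_2$ and $C_1$ large. By \eqref{sign}, \eqref{onOmega} and \eqref{outside}, we conclude that
\begin{equation}\label{mono}
V\Lambda\le-\frac{\sigma^2}{10r}\,n+O(\beta),\qquad\sigma|\nabla_x\Lambda|\le\frac{C\sigma^2}r\,n+O(\beta).
\end{equation}

\smallskip\noindent
\emph{Step 4: conservation of mass for $a$.} We have
$$\partial_t|a|^2+2\operatorname{div}\re(\bar a\,\gamma Da)=-2\operatorname{Im}(\bar a\,Pa).$$
Multiply by $\Lambda$, integrate over $\R^6$, and write $Da=\xi a+(D-\xi)a$. This gives
$$\int V\Lambda\,|a|^2+2\int\nabla_x\Lambda\cdot\gamma\re\big(\bar a\,(D-\xi)a\big)=O\big(\beta[a]^2\big).$$
Inserting \eqref{mono}, we find
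\begin{equation}\label{absorb}
\int n|a|^2\le\frac C\sigma\int n\,|a|\,|(D-\xi)a|+O\Big(\frac{\beta r}{\sigma^2}\Big)[a]^2 .
\end{equation}

Let $n_*$ be the supremum of $\int n|a|^2$ over all $a$ with spectrum in $B(\xi,c_0\sigma)$ and $[a]\le1$. It is finite, since $n$ is bounded. For such $a$, the function $(D_j-\xi_j)a$ has its spectrum in the same ball. It equals $\Xi_ja$, where $\Xi$ is now centered at $\xi$. By \eqref{comm}, $\|[P,\Xi_j]\|\lesssim N^2$. As $N^2/\beta=\sigma\ell\le2c_1\sigma$, we get for $c_1$ small
$$[(D_j-\xi_j)a]\le3c_0\sigma\,[a].$$
So \eqref{absorb} and the Cauchy--Schwarz inequality yield $n_*\le Cc_0\,n_*+O(\beta r/\sigma^2)$. For $c_0$ small, $n_*\lesssim\beta r/\sigma^2$. By \eqref{inner}, the left side in Proposition~\ref{osc} is therefore bounded by a constant times
$$\frac{\mu_0\beta r}{\sigma^2}\,[a]^2[a']^2=\frac{C_2}{\theta^5L^2r}\,[a]^2[a']^2 .$$
This proves Proposition~\ref{osc}. Theorem~\ref{th2} follows, and with it Theorems \ref{th3} and \ref{th1}. \qed

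\end{document}
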